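\documentclass[11pt]{amsart}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\def\wh{\widehat}
\newcommand{\id}{\operatorname{id}}

\title{Liouville domains in $\C^n$ which are not Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 6$ we construct a simply connected Liouville domain in the standard symplectic $\C^n$ which has the topology of a Weinstein domain, but whose completion is not symplectomorphic to any Weinstein manifold. Its symplectic cohomology vanishes over every ring. The obstruction comes from the rotation of the linearized Liouville flow, and is detected by a graded Lagrangian which appears after a non-exact deformation of the symplectic form.
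\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A Liouville domain is a compact manifold with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the dual vector field $Z$ points outwards along the boundary. It is Weinstein if $Z$ is gradient-like for a Morse function having the boundary as a regular level set. A Weinstein domain of dimension $2n$ is built from handles of index at most $n$, and for $n>2$ Eliashberg's existence theorem says that this, together with an almost complex structure, is all that is needed \cite{CE}. The first Liouville domains which are not Weinstein, due to McDuff \cite{McD}, Geiges \cite{Ge} and Mitsumatsu \cite{Mi}, are recognized by violating the topological condition.

It was long unknown whether a Liouville domain with the right topology can always be deformed to a Weinstein one. The results of Eliashberg--Ogawa--Yoshiyasu \cite{EOY} and Breen--Christian \cite{BC} on products with $\C$ pointed towards a positive answer. On the other hand, Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM} found that the Floer theory of the classical examples differs markedly from that of Weinstein domains. Counterexamples were recently obtained in \cite{Fake}, starting from the torus bundle domains of \cite{Ge,Mi}. The obstruction used there requires a closed $1$-form which is positive on the Liouville field, and such a form is never exact. That paper asks whether there is a simply connected example in dimension twelve, and also raises the case of vanishing symplectic homology.

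The most basic Liouville domains with vanishing symplectic cohomology are those which embed exactly into $\C^n$, namely the domains bounded by hypersurfaces of restricted contact type. Cieliebak and Eliashberg \cite{CE2} proved that a domain in $\C^n$, $n\ge 3$, with handles of index at most $n$ is smoothly isotopic to a rationally convex one. Murphy and Siegel \cite{MS} showed that Weinstein subdomains of $\C^n$ need not be flexible. This leaves open whether the difference between Liouville and Weinstein structures persists inside $\C^n$, and more generally whether a Liouville subdomain of a Weinstein domain is Weinstein as soon as its topology permits.

\subsection{Main results}
We show that the difference does persist, even for simply connected domains.

\begin{theo}\label{th:main}
For every $n\ge 6$ there are a compact domain $X\subset\C^n$ with smooth boundary, and a primitive $\lambda$ of the standard symplectic form on $\C^n$, such that $(X,\lambda)$ is a Liouville domain and:
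\begin{itemize}
\item[(1)] $X$ is simply connected and has a handle decomposition with handles of index at most $n$;
\item[(2)] the completion of $X$ is not symplectomorphic to any Weinstein manifold, of finite or infinite type. In particular, $X$ is not Liouville homotopic to a Weinstein domain.
\end{itemize}
\end{theo}

\begin{cor}\label{cor:main}
The symplectic cohomology of $X$ vanishes over every ring. Every Weinstein domain of dimension $2n\ge 12$ contains an exactly embedded Liouville domain with properties $(1)$ and $(2)$.
\end{cor}

\noindent
For $n=6$ this gives a twelve-dimensional example which is both simply connected and has vanishing symplectic cohomology. It is not a product with an exotic $\R^8$, which is the form envisaged in \cite{Fake}.

The proof compares two Liouville flows on the same symplectic manifold. Measured in a trivialization of the tangent bundle, the linearized flow of a suitably normalized Weinstein structure rotates by a bounded amount. We arrange for our Liouville flow to rotate at a positive rate. Following one flow backwards and the other forwards would then give a Hamiltonian isotopy which shifts gradings by an arbitrarily large amount. This is impossible in the presence of a closed graded Lagrangian with non-zero Floer cohomology.

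Vanishing symplectic cohomology stands in the way of finding such a Lagrangian in $X$ itself. We therefore take $X$ to be a product, one of whose factors is the six-dimensional manifold of Maydanskiy \cite{May}. Harris \cite{Ha} observed that this manifold contains a Lagrangian sphere after an arbitrarily small non-exact deformation. These spheres degenerate as the deformation is turned off, but we prove that their phases stay bounded. This is enough to pass the obstruction to the limit.

\begin{remark}{\rm
The use of a torus bundle domain, and of the circle-valued function which increases along its Liouville flow, to obstruct Weinstein structures appears in \cite{Fake}. Here that function twists a trivialization, so that its effect survives after the fundamental group is killed. Deriving a contradiction from a shift of gradings is a method of Seidel \cite{Se-gr}, and Harris's observation rests on Seidel's deformation of squared Dehn twists \cite{Se-tw}. The embedding into $\C^n$ depends on the theorem of Murphy and Siegel that Maydanskiy's manifold lies in a flexible domain. We do not treat $n\le 5$, and we do not decide whether $\partial X$ has some other, Weinstein, filling.}
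\end{remark}

The paper is organized as follows. Section \ref{s:rot} collects the properties of rotation numbers, and Section \ref{s:obs} formulates the obstruction. The two factors of $X$ are constructed in Sections \ref{s:V} and \ref{s:E}. Section \ref{s:floer} contains the Floer-theoretic argument, and Section \ref{s:emb} embeds the product into $\C^n$ and completes the proofs. The bound on the rotation of Weinstein flows is proved in the appendix.

\section{Rotation numbers}\label{s:rot}

The material in this section is standard; compare \cite{BG,Se-gr}. Let $\cG$ be the universal cover of the group of positive multiples of linear symplectic automorphisms of $\C^n$. It acts on the universal cover of the Lagrangian Grassmannian, whose points are called graded Lagrangian planes. The latter carries the real-valued phase $\alpha$, with $\det^2=e^{2\pi i\alpha}$.

Each $g\in\cG$ has a polar decomposition $g=cup$, where $c>0$, $u$ lies in the universal cover of $U(n)$, and $p$ is positive definite and symplectic. We set $\rho(g)=\rho(u)$, where $\rho(u)$ is the continuous homomorphism defined by $\det(u)^2=e^{2\pi i\rho(u)}$. The function $\rho$ is additive under direct sums, and
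\begin{equation}\label{eq:unitary}
\rho(g^{-1})=-\rho(g),\qquad \rho(ugu')=\rho(u)+\rho(g)+\rho(u')
\end{equation}
for unitary $u,u'$.

\begin{lemma}\label{l:rot}
\begin{itemize}
\item[(1)] For every graded Lagrangian plane $\ell$ we have $|\alpha(g\ell)-\alpha(\ell)-\rho(g)|\le n/2$.
\item[(2)] $|\rho(gg')-\rho(g)-\rho(g')|\le 2n$.
\item[(3)] If $g_t$ is a one-parameter subgroup, then $|\rho(g_t)-t\rho(g_1)|\le 4n$ for $|t|\le 1$.
\end{itemize}
\end{lemma}

\begin{proof}
The factor $u$ changes all phases by exactly $\rho(u)$. Since $\langle p^tv,v\rangle>0$ for $v\ne0$, the planes $p^t\ell$ are transverse to $i\ell$. They are therefore graphs of symmetric matrices over $\ell$, and their phase differs from that of $\ell$ by $\frac1\pi\sum\arctan s_j$, where the $s_j$ are the eigenvalues. This proves (1), and (2) follows by applying (1) three times.

By (2), $|\rho(g^k)-k\rho(g)|\le 2nk$ for $k\ge1$. For $t=a/b\in(0,1]$ the identity $g_t^b=g_1^a$ gives $|b\rho(g_t)-a\rho(g_1)|\le 2n(a+b)$. Now (3) follows by continuity and \eqref{eq:unitary}.
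\end{proof}

A \emph{framing} of a symplectic manifold is a trivialization of its tangent bundle as a symplectic vector bundle. Let $f$ be a diffeomorphism of framed manifolds which multiplies the symplectic form by a positive constant. A \emph{lift} of $f$ is a continuous lift of its differential to a map into $\cG$, and we write $\rho(f;x)$ for the value of $\rho$ on this lift at $x$. Lifts exist on simply connected manifolds. If $f$ is the end of an isotopy starting at the identity, we always use the lift determined by the isotopy. By Lemma \ref{l:rot}(2),
\begin{equation}\label{eq:chain}
|\rho(f\circ f';x)-\rho(f;f'(x))-\rho(f';x)|\le 2n.
\end{equation}
In particular, if $\phi_s$ is a Liouville flow and $P$ is compact, there is a constant $B_P$ such that
\begin{equation}\label{eq:linear}
|\rho(\phi_s;x)|\le B_P(s+1)\quad\text{whenever } \phi_{[0,s]}(x)\subset P.
\end{equation}

\begin{remark}\label{rmk:framings}{\rm
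Two framings of a simply connected manifold differ by a map which lifts to $\cG$. Hence a change of framing alters $\rho(f;x)$ by an amount which is bounded, independently of $f$, as long as $x$ and $f(x)$ remain in fixed compact sets.

We shall also meet closed forms $\omega_\eps$ which converge to a symplectic form $\omega$ in $C^\infty_{loc}$ as $\eps\to0$. On any compact set and for small $\eps$, the symplectic Gram--Schmidt process turns a framing for $\omega$ into one for $\omega_\eps$. We use these framings without further mention. They converge to the original one, so the bounds just described are uniform in $\eps$.}
\end{remark}

\section{An obstruction to Weinstein structures}\label{s:obs}

Let $Y$ be a framed Liouville manifold, with complete Liouville flow $\phi_s$.

\begin{defi}
A compact set $Q\subset Y$ is \emph{drifting} if $\phi_{-s}(Q)\subset Q$ for all $s\ge 0$ and
$$
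\min_{x\in\phi_{-s}(Q)}\rho(\phi_s;x)\longrightarrow+\infty\quad\text{as } s\to+\infty .
$$
It is \emph{anchored} if there is a constant $C$ with the following property: for the time-one map $\psi$ of every compactly supported Hamiltonian isotopy of $Y$, there is a point $x\in Q$ such that $\psi(x)\in Q$ and $|\rho(\psi;x)|\le C$.
\end{defi}

\begin{prop}\label{pr:obs}
If $Y$ is simply connected and contains a compact set which is both drifting and anchored, then $Y$ is not symplectomorphic to a Weinstein manifold.
\end{prop}

\begin{proof}
Suppose that it is, and let $Q$ be the compact set. By Proposition \ref{pr:weinstein} there is a second primitive of the symplectic form whose Liouville flow $\phi'_s$ is complete and satisfies $|\rho(\phi'_{-s};x)|\le C'$ for all $x\in Q$ and $s\ge 0$. The maps
$$
\psi_s=\phi_s\circ\phi'_{-s}
$$
form a symplectic isotopy, which is Hamiltonian because $Y$ is simply connected. If $x$ and $\psi_s(x)$ both lie in $Q$, then $\phi'_{-s}(x)\in\phi_{-s}(Q)$, so by \eqref{eq:chain}
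$$
\rho(\psi_s;x)\ge \min_{y\in\phi_{-s}(Q)}\rho(\phi_s;y)-C'-2n .
$$
Fix $s$ so large that the right hand side exceeds $C$. Cutting off the Hamiltonian outside a neighborhood of $\bigcup_{0\le t\le s}\psi_t(Q)$ gives a compactly supported isotopy which violates the definition of an anchored set.
\end{proof}

\section{The Liouville domain $V$}\label{s:V}

In this section we construct the factor which is responsible for the drift.

\begin{prop}\label{pr:V}
For every $m\ge3$ and $B>0$ there are a framed Liouville domain $V$ of dimension $2m$, a Liouville subdomain $U\subset V$, and a Lagrangian torus $T$ in the interior of $U$, such that:
\begin{itemize}
\item[(1)] $V$ is simply connected and has a handle decomposition with handles of index at most $m+1$; moreover $H_k(V;\Z)=0$ for $k>m$, and $H_m(V;\Z)=\Z$;
\item[(2)] there is a constant $B'$ with $\rho(\phi_s;x)\ge Bs-B'$ for all $s\ge 0$ and $x\in\phi_{-s}(U)$;
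\item[(3)] $T$ has zero Maslov class, and $\pi_2(U,T)=0$.
\end{itemize}
\end{prop}

We begin with the torus bundle domain of \cite{Ge,Mi}. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2=\R^2/\Z^2$, and let $(x,y)$ be linear coordinates on $\R^2$ in which $A(x,y)=(\kappa x,\kappa^{-1}y)$, with $\kappa>1$. In $T^*T^2$, with its Liouville form $p\,dx+q\,dy$, consider
$$
\Omega=\{q>0,\ |pq|\le 1\},\qquad \theta=\frac{\log q}{\log\kappa}.
$$
The cotangent lift $(x,y,p,q)\mapsto(\kappa x,\kappa^{-1}y,\kappa^{-1}p,\kappa q)$ of $A$ preserves $\Omega$, the Liouville form and the function $pq$, and it increases $\theta$ by one. The Liouville field $Z=p\partial_p+q\partial_q$ satisfies
\begin{equation}\label{eq:theta}
Z\cdot(pq)=2pq,\qquad Z\cdot\theta=1/\log\kappa .
\end{equation}

Let $\zeta=e^{\pi i/3}$, and let $\Sigma$ be the complement of a small open round disc about $0$ in $\C/(\Z+\Z\zeta)$. Choose a primitive of the standard area form which makes $\Sigma$ a Liouville domain. By averaging we may assume that it is invariant under multiplication by $\zeta$. Let $\Z$ act on $\Omega\times\Sigma$ by the cotangent lift of $A$ on the first factor and by $\zeta$ on the second, and set
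$$
U=\big((\Omega\times\Sigma)/\Z\big)\times D^*T^{m-3}.
$$
This is compact, and the Liouville field points outwards along each face. After rounding corners it is a Liouville domain. We take
$$
T=\{p=0,\ q=1\}\times\gamma\times T^{m-3},
$$
where $\gamma$ is a straight closed geodesic in the interior of $\Sigma$.

\begin{lemma}\label{l:topU}
The domain $U$ has a handle decomposition with handles of index at most $m+1$. We have $H_k(U;\Z)=0$ for $k>m$, $H_m(U;\Z)=\Z$, and $\pi_2(U,T)=0$.
\end{lemma}

\begin{proof}
The map $\theta:U\to\R/\Z$ is a fibration with fiber $T^2\times[-1,1]\times\Sigma\times D^*T^{m-3}$. The fiber has handles of index at most $m$, which gives the first claim. The fibration also shows that $U$ is aspherical and that $\pi_1(T)$ injects into $\pi_1(U)$, whence $\pi_2(U,T)=0$.

By the K\"unneth formula it suffices to compute the homology for $m=3$. Then $U$ is homotopy equivalent to the mapping torus of $f=A\times\zeta$ on $T^2\times\Sigma$. On $H_3(T^2\times\Sigma)=H_1(\Sigma)=\Z[\zeta]$, the map $1-f_*$ is multiplication by the unit $1-\zeta$. On
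$$
H_2(T^2\times\Sigma)=H_2(T^2)\oplus \big(H_1(T^2)\otimes H_1(\Sigma)\big)
$$
its kernel is the first summand, because the eigenvalues of $f_*$ on the second are $\kappa^{\pm1}\zeta^{\pm1}$. The Wang sequence gives $H_k(U)=0$ for $k\ge4$ and $H_3(U)=\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:V}]
The vector fields $q^{-1}\partial_p,\ q\partial_x,\ q\partial_q,\ q^{-1}\partial_y$ form a $\Z$-invariant framing of $\Omega$. On $D^*T^{m-3}$ we use the constant framing. Given an integer $N$, we frame the tangent spaces of $\Sigma$, which are copies of $\C$, by the unit vector
$$
e^{\pi i\theta/3-2\pi iN\theta}.
$$
This is $\Z$-invariant as well, so we obtain a framing of $U$. Write $\rho_N$ for the corresponding rotation numbers. By \eqref{eq:unitary}, \eqref{eq:theta} and \eqref{eq:linear}, for $x\in\phi_{-s}(U)$ we have
$$
\rho_N(\phi_s;x)=\rho_0(\phi_s;x)+\frac{2Ns}{\log\kappa}\ge \frac{2Ns}{\log\kappa}-B_U(s+1),
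$$
where $B_U$ does not depend on $N$. Thus (2) holds for large $N$, which we now fix. Since $\theta$ vanishes on $T$, the tangent plane of $T$ is constant in our framing. With Lemma \ref{l:topU} this proves (3).

Every loop in $U$ can be pushed into the face $\{pq=1\}$. Hence we can find disjoint embedded isotropic circles in $\partial U$ which normally generate $\pi_1(U)$. Let $V$ be obtained by attaching Weinstein $2$-handles along them. Each attachment depends on a trivialization of the conformal symplectic normal bundle of the circle, which has complex rank $m-2\ge1$. The obstruction to extending our framing over the handle lies in $\pi_1U(m)$, and changing the trivialization changes it through the isomorphism $\pi_1U(m-2)\to\pi_1U(m)$. We choose the trivializations for which the framing extends. The handles do not affect homology in degrees above two, so (1) follows from Lemma \ref{l:topU}.
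\end{proof}

\section{Maydanskiy's manifold and its deformations}\label{s:E}

The second factor is provided by the following quantitative form of Harris's observation \cite{Ha}.

\begin{prop}\label{pr:E}
There are simply connected framed Liouville manifolds $(E,\omega_E)$ and $(E',\omega_{E'})$ of dimension six and finite type, a Lagrangian sphere $L\subset E'$, a closed $2$-form $\sigma$ on $E'$ vanishing near $L$, and diffeomorphisms $\iota_\eps:E'\to E$, defined for small $\eps>0$, such that:
\begin{itemize}
\item[(1)] $E$ is the completion of a domain with handles of index at most three, and every compact subset of $E$ embeds symplectically into $\C^3$;
\item[(2)] $(\iota_\eps)_*(\omega_{E'}+\eps\sigma)\to\omega_E$ in $C^\infty_{loc}$ as $\eps\to0$;
\item[(3)] the images of any compact set under the maps $\iota_\eps$, or under their inverses, lie in a compact set independent of $\eps$;
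\item[(4)] for suitable lifts, $\rho(\iota_\eps;y)$ is bounded uniformly in $\eps$ and $y\in L$.
\end{itemize}
\end{prop}

\noindent
In (4), $\iota_\eps$ is regarded as a symplectic map for the form $\omega_{E'}+\eps\sigma$ and its push-forward. These maps need not converge as $\eps\to0$.

\subsection{Squared Dehn twists}
Let $(M,\lambda_M)$ be the completed four-dimensional $A_2$ Milnor fiber, with $\omega_M=d\lambda_M$. It is simply connected, admits a framing, and retracts onto two Lagrangian spheres $S$ and $S'$ which meet transversely in one point. Identify a neighborhood of $S'$ with
$$
D_{2\delta}=\{(u,v)\in\R^3\times\R^3:\ |v|=1,\ \langle u,v\rangle=0,\ |u|<2\delta\}\subset T^*S^2,
$$
and let $\eta$ be the pullback of the area form of $S^2$. Choose a closed $2$-form $\sigma$ on $M$ with $\int_{S'}\sigma=\int_{S'}\eta$ and $\int_S\sigma=0$. After adding an exact form, we may assume that $\sigma$ vanishes on a neighborhood $\mathcal N$ of $S$.

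The first part of the next lemma is Seidel's argument from \cite[\S1]{Se-tw}.

\begin{lemma}\label{l:twist}
For small $\eps\ge0$ there is a smooth family of diffeomorphisms $g_\eps$ of $M$, supported in a fixed compact set and preserving $\omega_M+\eps\sigma$, such that $g_0=\tau_{S'}^{\pm2}$ is a squared Dehn twist. For $\eps>0$, $g_\eps$ is the time-one map of the flow $\gamma^t_\eps$ of a function $G_\eps$, also supported in a fixed compact set. The quantities $G_\eps(x)$ and $\rho(\gamma_\eps^t;x)$, for $x$ in any compact set and $|t|\le1$, are bounded uniformly in $\eps$.
\end{lemma}

\begin{proof}
Since $\sigma-\eta$ is exact on $D_{2\delta}$, Moser's argument gives a smooth family of embeddings $D_\delta\to D_{2\delta}$, starting at the inclusion, which pull $\omega_M+\eps\sigma$ back to $\omega_M+\eps\eta$. Conjugation by such a family changes rotation numbers by a bounded amount. We may therefore work on $D_\delta$ with the form $\omega_M+\eps\eta$.

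The action of $SO(3)$ is Hamiltonian. Its moment map $\mu_\eps$ is $u\times v+\eps v$, up to signs, so that $|\mu_\eps|=\sqrt{|u|^2+\eps^2}$. Choose a function $R$ with $R'=2\pi$ on $[0,\delta/3]$ and $R=0$ on $[2\delta/3,\infty)$, and put $G_\eps=R(|\mu_\eps|)$. For $\eps>0$ this is smooth, with flow
$$
\gamma^t_\eps(x)=\exp(t\xi)\,x,\qquad \xi=R'(|\mu_\eps(x)|)\,\frac{\mu_\eps(x)}{|\mu_\eps(x)|}\in\R^3\cong\mathfrak{so}(3).
$$
The map $g_\eps=\gamma^1_\eps$ is the identity where $|\mu_\eps|\le\delta/3$. It therefore extends smoothly to $\eps=0$, where the formula is that of a squared Dehn twist.

The lift of $g_\eps$ determined by the flow is the one which is trivial near $\partial D_\delta$. Hence $\rho(g_\eps;x)$ is bounded uniformly, by smoothness in $\eps$. Now fix $x$, and with it $\xi$. The flows $\gamma_\eps^t$ and $\exp(t\xi)$ commute, so $\exp(-t\xi)\circ\gamma^t_\eps$ is a flow which fixes $x$. Its differential at $x$ is a one-parameter subgroup $b_t$. As $|\xi|\le\max|R'|$, the rotation numbers of $\exp(t\xi)$ are uniformly bounded for $|t|\le1$. By \eqref{eq:chain}, $\rho(\gamma^t_\eps;x)-\rho(b_t)$ is then uniformly bounded. Taking $t=1$ bounds $\rho(b_1)$, and Lemma \ref{l:rot}(3) bounds $\rho(b_t)$ for all $|t|\le1$.
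\end{proof}

\subsection{Two Lefschetz fibrations}
We use the standard exact Lefschetz fibration over $\C$ with fiber $M$, one critical point over $0$, and vanishing cycle $S$ \cite[\S1]{Se-les}. We normalize it and its $1$-form $\Theta$ as follows:
\begin{itemize}
\item away from a part modelled on a small neighborhood of $S$ inside $\mathcal N$, it is a product with $\Theta=\lambda_M$;
\item over $\{|z|\ge1\}$ it is pulled back from the unit circle;
\item over $\{|z|\ge 1,\ \mathrm{Re}\,z\ge0\}$ the product structure extends to the whole fiber, again with $\Theta=\lambda_M$.
\end{itemize}
By the first property, $\sigma$ extends to a closed form on the total space, which vanishes on the non-trivial part.

Write $z=a+ib$. Let $E_-$ be this fibration with its base translated by $-3$, and let $E_+$ be obtained from $E_-$ by $z\mapsto-z$. Both are products over the strip $\{|a|<1\}$. For a large constant $c$, the form $\omega=d\Theta+c\,da\wedge db$ is symplectic on both. Given a compactly supported diffeomorphism $g$ of $M$, define
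$$
E(g)=E_-|_{\{a<1\}}\ \cup\ E_+|_{\{a>-1\}},
$$
where $(x,z)\in E_-$ is identified with $(g(x),z)\in E_+$ over the strip. On the strip we always use the coordinates of $E_-$. We set
$$
E'=E(\id),\qquad E=E(g_0),
$$
with the symplectic forms induced by $\omega$. The closed form $\omega+\eps\sigma$ is defined on $E'$ and on $E(g_\eps)$. In $E'$ the two thimbles over the real segment $[-3,3]$ match up to form a Lagrangian sphere $L$, near which $\sigma=0$.

Fix a function $\chi:(-1,1)\to[0,1]$ which equals $0$ near $-1$ and $1$ near $1$. We have $g_0^*\lambda_M=\lambda_M+dk$ with $k$ compactly supported. A primitive on $E$ is obtained by replacing $\Theta$ with $\lambda_M+d(\chi(a)k)$ over the strip, and adding $\frac c2(a\,db-b\,da)$ everywhere. On $E'$ we do the same with $k=0$. At infinity in the fiber, the Liouville field is the product one. For large $|z|$ the fibration is flat, and the projection of the Liouville field to the base is $\frac12(a\partial_a+b\partial_b)$ plus a bounded term. Hence $E$ and $E'$ are completions of Liouville domains.

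Up to deformation, these are the Weinstein domains with fiber $M$ and vanishing cycles $(S,g_0^{-1}S)$ and $(S,S)$, obtained from the product of the fiber with a disc by attaching two $3$-handles \cite{GP}. They are simply connected, have $c_1=0$ and have the homotopy type of $3$-complexes, so they admit framings. The sign in $g_0=\tau_{S'}^{\pm2}$ is immaterial, since the two vanishing cycles may be permuted cyclically and moved by a common symplectomorphism. Thus $E$ is Maydanskiy's manifold, with vanishing cycles $(S,\tau_{S'}^2S)$.

We need two results from the literature.

\begin{theo}[Murphy--Siegel \cite{MS}]\label{th:MS}
Adding $S'$ as a third vanishing cycle to $(S,\tau_{S'}^2S)$, in a suitable position, gives a Weinstein domain which is deformation equivalent to a flexible one.
\end{theo}

\begin{theo}[Eliashberg--Murphy \cite{EMu}]\label{th:EM}
Let $W$ be a flexible Weinstein domain of dimension $2r\ge6$. If $W$ has a smooth embedding into $\C^r$ whose differential is homotopic to a symplectic bundle isomorphism, then $W$ embeds symplectically into $\C^r$.
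\end{theo}

\begin{proof}[Proof of Proposition \ref{pr:E}]
(1) The vanishing cycles $S$ and $S'$ by themselves define the $6$-ball. The domain $W$ of Theorem \ref{th:MS} is therefore a ball with one $3$-handle. A $2$-sphere in $S^5$ is unknotted and $\pi_2SO(3)=0$, so $W$ is diffeomorphic to $S^3\times D^3$. Since $\pi_3(SO(6)/U(3))=\pi_3(\C P^3)=0$, any orientation preserving embedding $W\to\C^3$ satisfies the hypothesis of Theorem \ref{th:EM}. Deformation equivalent domains have symplectomorphic completions \cite[Proposition 11.8]{CE}. Using Liouville flows, every compact subset of $E$ thus embeds into the flexible domain after its form is multiplied by a small constant. A dilation of $\C^3$ removes the constant.

(2), (3) We define diffeomorphisms $j_\eps:E\to E(g_\eps)$ and, for $\eps>0$, $\Psi_\eps:E'\to E(g_\eps)$. Both are the identity of $E_-$ over $\{a\le-1\}$ and of $E_+$ over $\{a\ge1\}$. Over the strip,
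\begin{align*}
j_\eps(x,a,b)&=\big(g_{\chi(a)\eps}^{-1}\,g_0(x),\ a,\ b\big),\\
\Psi_\eps(x,a,b)&=\big(\gamma_\eps^{-\chi(a)}(x),\ a,\ b-c^{-1}\chi'(a)G_\eps(x)\big).
\end{align*}
Near $a=\pm1$ these formulas agree with the gluing. With the convention that the Hamiltonian vector field of $G$ is dual to $-dG$, the first component of $\Psi_\eps$ pulls $\omega_M+\eps\sigma$ back to $\omega_M+\eps\sigma+\chi'\,da\wedge dG_\eps$. The last two pull $c\,da\wedge db$ back to $c\,da\wedge db-\chi'\,da\wedge dG_\eps$. Hence $\Psi_\eps$ preserves $\omega+\eps\sigma$.

Set $\iota_\eps=j_\eps^{-1}\circ\Psi_\eps$. The form in (2) is $j_\eps^*(\omega+\eps\sigma)$, which is smooth in $\eps\ge0$ and equals $\omega_E$ at $\eps=0$. Property (3) holds because $j_\eps$ and $\Psi_\eps$ preserve $a$, move $x$ within a fixed compact set, and change $b$ by a uniformly bounded amount.

(4) Over $\{a\le-1\}$ the map $\iota_\eps$ is the identity of $E_-$, and we choose the lifts so that they converge there. Over the strip, the smoothness of the family $j_\eps$ and Remark \ref{rmk:framings} allow us to replace $\iota_\eps$ by $\Psi_\eps$ and to use product framings. For a Lagrangian plane $\ell\subset T_xM$,
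$$
D\Psi_\eps(\ell\oplus\R\partial_b)=D\gamma_\eps^{-\chi(a)}(\ell)\oplus\R\partial_b .
$$
Following this identity from $a=-1$ and applying Lemma \ref{l:rot}(1), we see that the rotation number of $\Psi_\eps$ differs from $\rho(\gamma_\eps^{-\chi(a)};x)$ by a bounded amount. The latter is bounded by Lemma \ref{l:twist}. Finally, over $\{a\ge1\}$ the map $\iota_\eps$ is the identity of $E_+$. Its rotation number on this part of $L$ therefore has uniformly bounded oscillation, and we have just bounded it at $a=1$.
\end{proof}

\section{Floer cohomology in the deformed product}\label{s:floer}

Fix $n\ge6$ and let $m=n-3$. By Proposition \ref{pr:E}(3) we can choose a Liouville domain $F\subset E$, with completion $E$, which contains $\iota_\eps(L)$ for all small $\eps$. Let $B_F$ be as in \eqref{eq:linear}, and apply Proposition \ref{pr:V} with $B=B_F+1$. Writing $\wh V$ for the completion of $V$, we set
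$$
Y=\wh V\times E,\qquad Q=U\times F,
$$
with the product Liouville form and framing.

\begin{theo}\label{th:Y}
The manifold $Y$ is not symplectomorphic to a Weinstein manifold.
\end{theo}

Floer theory will be applied in the auxiliary manifold $Y'=\wh V\times E'$. Let $\omega'$ be its exact symplectic form, and put $\omega'_\eps=\omega'+\eps\sigma$. The submanifold $K=T\times L$ is Lagrangian for all of these forms, which coincide near it. Its Maslov class is zero, so it has a real-valued phase function $\alpha_K$.

\begin{lemma}\label{l:floer}
There is a constant $C_0$ with the following property. Let $P\subset Y'$ be compact, and let $\eps$ be sufficiently small, depending on $P$. Then, for the time-one map $\psi$ of any $\omega'_\eps$-Hamiltonian isotopy supported in $P$, there is a point $y\in K$ with $\psi(y)\in K$ and $|\rho(\psi;y)|\le C_0$.
\end{lemma}

\begin{proof}
Choose a product almost complex structure $J=J_1\times J_2$ compatible with $\omega'$. We require both factors to be of contact type at infinity, and $J_1$ to be of contact type along $\partial U$ as well.

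Every $J$-holomorphic disc with boundary on $K$ is constant. Indeed, its second component has zero area because $L$ is exact. Its first component lies in $U$ by the integrated maximum principle \cite[Lemma 7.2]{AS}, and then has zero area because $\pi_2(U,T)=0$.

Let $D$ be a product of large Liouville domains in the two factors, with $P\cup K$ in its interior. Take $\eps$ so small that $\omega'_\eps$ tames $J$ on $D$. Assume first that $\psi(K)$ is transverse to $K$, allowing the support to be any compact subset of the interior of $D$. We consider Floer strips for a generic family $J_t$ which is tamed by both $\omega'$ and $\omega'_\eps$ on $D$, and equals $J$ for $t=0,1$ and outside a compact subset of the interior of $D$. The maximum principle, applied in each factor, confines the strips to $D$. There are no sphere bubbles, since $\omega'$ is exact, and we have just excluded disc bubbles. The same holds for continuation maps.

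The usual construction (\cite{Fl}; see \cite[\S8]{Se-q} for Lagrangians which bound no holomorphic discs) therefore gives a Floer complex over the Novikov field with coefficients in $\Z/2$, whose cohomology is that of $K$. It is $\Z$-graded, and the degree of a generator differs by at most $n$ from the difference of the phases of the two Lagrangians there \cite{Se-gr}. Since the cohomology is non-zero and lies in degrees $0,\dots,n$, there is a point $y\in K$ with $\psi(y)\in K$ and
$$
|\alpha(D\psi(T_yK))-\alpha_K(\psi(y))|\le 2n .
$$
By Lemma \ref{l:rot}(1), $|\rho(\psi;y)|\le C_0:=\max\alpha_K-\min\alpha_K+3n$. The general case follows by perturbing the Hamiltonian in the interior of $D$ and passing to a limit, as $K$ is compact.
\end{proof}

\begin{lemma}\label{l:anchored}
The set $Q\subset Y$ is anchored.
\end{lemma}

\begin{proof}
Let $H$ be a compactly supported time-dependent Hamiltonian on $Y$, with time-one map $\psi$. Put $I_\eps=\id\times\iota_\eps:Y'\to Y$ and $\omega_\eps=(I_\eps)_*\omega'_\eps$. Let $\psi_\eps$ be the time-one map of $H$ with respect to $\omega_\eps$. By Proposition \ref{pr:E}(2), these isotopies are defined for small $\eps$ and converge in $C^1$ to the original one.

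By Proposition \ref{pr:E}(3), the Hamiltonians $H\circ I_\eps$ are supported in a compact set independent of $\eps$. Lemma \ref{l:floer} thus applies to $I_\eps^{-1}\psi_\eps I_\eps$ for all small $\eps$, and gives points $y_\eps\in K$. Both $x_\eps=I_\eps(y_\eps)$ and $\psi_\eps(x_\eps)$ lie in $I_\eps(K)\subset Q$. If $C_1$ is the bound in Proposition \ref{pr:E}(4), then \eqref{eq:chain} gives
$$
|\rho(\psi_\eps;x_\eps)|\le C:=C_0+2C_1+4n .
$$
The constant $C$ does not depend on $H$. Any limit point $x$ of the $x_\eps$ as $\eps\to0$ satisfies $x\in Q$, $\psi(x)\in Q$ and $|\rho(\psi;x)|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Y}]
The set $Q$ is preserved by the backward Liouville flow. By Proposition \ref{pr:V}(2) and \eqref{eq:linear}, $\rho(\phi_s;x)\ge s-B'-B_F$ for $x\in\phi_{-s}(Q)$, so $Q$ is drifting. It is anchored by Lemma \ref{l:anchored}. Since $Y$ is simply connected, Proposition \ref{pr:obs} applies.
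\end{proof}

\section{The embedding into $\C^n$}\label{s:emb}

We use Gromov's $h$-principle in the following form \cite[Theorem 12.1.1]{EMi}. Consider an embedding, of codimension at least four, of an open exact symplectic manifold into $\C^n$. If its differential is homotopic through injective bundle maps to a symplectic one, then it is isotopic to a symplectic embedding whose differential is homotopic to the latter through symplectic bundle maps.

\begin{lemma}\label{l:emb}
For some $r>0$, the product $V\times B^6(r)$ embeds symplectically into $\C^n$.
\end{lemma}

\begin{proof}
Let $V^+$ be the interior of a slight enlargement of $V$. By the Smale--Hirsch theorem, $V^+$ has an immersion into $\C^n$ whose differential is homotopic to the framing $TV^+\to\C^m\subset\C^n$. By Proposition \ref{pr:V}(1), $V^+$ can be isotoped into any neighborhood of a complex of dimension at most $m+1<n$. A generic immersion is an embedding near this complex, so we may take the immersion to be an embedding. The $h$-principle makes it symplectic, with trivial symplectic normal bundle. The symplectic neighborhood theorem now gives the result.
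\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $f:F\to\C^3$ be a symplectic embedding, as in Proposition \ref{pr:E}(1). For large $s$, the map $e^{-s/2}f\circ\phi_s$ embeds $\phi_{-s}(F)$ symplectically into $B^6(r)$. Let $X$ be the Liouville domain obtained by rounding the corners of $V\times\phi_{-s}(F)$. By Lemma \ref{l:emb} it embeds symplectically into $\C^n$. As $X$ is simply connected, its Liouville form differs from the standard one by the differential of a function. Extending this function to $\C^n$ gives the primitive $\lambda$.

The completion of $X$ is $Y$. Hence (2) follows from Theorem \ref{th:Y} and \cite[Proposition 11.8]{CE}.

For (1), note that $X$ has a handle decomposition with handles of index at most $(m+1)+3\le 2n-3$. Thus $\partial X$ is connected and, like $X$, simply connected. By Proposition \ref{pr:V}(1) and the K\"unneth formula, $H_k(X;\Z)=0$ for $k>n$ and $H_n(X;\Z)=H_3(F;\Z)$ is free. Smale's theorem \cite{Sm} states that a compact simply connected manifold of dimension at least six with simply connected boundary has a handle decomposition containing only the handles required by its integral homology. In our case these have index at most $n$.
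\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The domain $X$ is exactly embedded in a large ball. The symplectic cohomology of a ball is zero and the Viterbo restriction map is a unital ring homomorphism \cite{Ri}, which gives the first claim. After rescaling, $X$ fits into a Darboux chart of any Weinstein domain of dimension $2n$, and the embedding is exact because $X$ is simply connected.
\end{proof}

\appendix

\section{A rotation bound for Weinstein flows}

By a Weinstein manifold we mean an exact symplectic manifold whose Liouville field is complete and gradient-like for an exhausting Morse function. There may be infinitely many critical points.

\begin{prop}\label{pr:weinstein}
Let $(Y,\omega)$ be a framed symplectic manifold which is symplectomorphic to a Weinstein manifold, and let $Q\subset Y$ be compact. Then $\omega$ has a primitive with complete Liouville flow $\phi'_s$ such that $\rho(\phi'_{-s};x)$ is bounded for $x\in Q$ and $s\ge0$.
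\end{prop}

\begin{proof}
Pull the Weinstein structure back to $Y$, and denote its Liouville field and Morse function by $Z'$ and $f$. Choose a regular sublevel set $Y_0$ containing $Q$. It contains finitely many critical points. By \cite[Proposition 12.12]{CE}, a Weinstein homotopy supported near a non-degenerate critical point makes the structure agree there with any given local model of the same index. By Moser's argument we may keep $\omega$ fixed while doing so. We may therefore assume that each critical point $p\in Y_0$ has a Darboux ball $O_p$ in which
$$
Z'=\sum_{j\le k}(-x_j\partial_{x_j}+2y_j\partial_{y_j})+\frac12\sum_{j>k}(x_j\partial_{x_j}+y_j\partial_{y_j}).
$$
We take these balls to be closed and disjoint. In the coordinate framing the linearized flow is positive and diagonal, so its rotation number is zero. By Remark \ref{rmk:framings}, the rotation number along any piece of trajectory contained in some $O_p$ is bounded independently of its duration.

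Choose smaller concentric open balls $O'_p$. On $Y_0\setminus\bigcup O'_p$ the function $Z'\cdot f$ has a positive lower bound. Hence a backward trajectory in $Y_0$ spends a total time at most $t_1$ in this set, for some constant $t_1$. There is also a constant $t_0>0$ such that every passage from $O'_p$ to $\partial O_p$ spends time at least $t_0$ there.

Cut a backward trajectory when it first reaches the closure of some $O'_p$, then when it next leaves $O_p$, then when it next reaches the closure of one of the smaller balls, and so on. This produces at most $2t_1/t_0+3$ pieces. Each of them either lies in one of the $O_p$ or has duration at most $t_1$. The rotation number along a piece of either kind is uniformly bounded, and the result follows from \eqref{eq:chain}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. \textbf{14} (2010), 627--718.

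\bibitem{BG} J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. \textbf{294} (1992), 235--265.

\bibitem{BC} J.~Breen and A.~Christian, \emph{Torus bundle Liouville domains are stably Weinstein}, arXiv:2109.07615.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

\bibitem{CE2} K.~Cieliebak and Y.~Eliashberg, \emph{The topology of rationally and polynomially convex domains}, Invent. Math. \textbf{199} (2015), 215--238.

\bibitem{CLMM} K.~Cieliebak, O.~Lazarev, T.~Massoni and A.~Moreno, \emph{Floer theory of Anosov flows in dimension three}, arXiv:2211.07453.

\bibitem{EMi} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.

\bibitem{EMu} Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. \textbf{23} (2013), 1483--1514.

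\bibitem{EOY} Y.~Eliashberg, N.~Ogawa and T.~Yoshiyasu, \emph{Stabilized convex symplectic manifolds are Weinstein}, Kyoto J. Math. \textbf{61} (2021), 323--337.

\bibitem{Fake} \emph{Fake Weinstein manifolds exist}, preprint (2026), arXiv:2612.36635.

\bibitem{Fl} A.~Floer, \emph{Morse theory for Lagrangian intersections}, J. Differential Geom. \textbf{28} (1988), 513--547.

\bibitem{Ge} H.~Geiges, \emph{Examples of symplectic $4$-manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. \textbf{27} (1995), 278--280.

\bibitem{GP} E.~Giroux and J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. \textbf{21} (2017), 963--997.

\bibitem{Ha} R.~Harris, \emph{Distinguishing between exotic symplectic structures}, J. Topol. \textbf{6} (2013), 1--29.

\bibitem{May} M.~Maydanskiy, \emph{Exotic symplectic manifolds from Lefschetz fibrations}, arXiv:0906.2224.

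\bibitem{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991), 651--671.

\bibitem{Mi} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier \textbf{45} (1995), 1407--1421.

\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. \textbf{22} (2018), 2367--2401.

\bibitem{Ri} A.~Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. \textbf{6} (2013), 391--489.

\bibitem{Se-gr} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000), 103--149.

\bibitem{Se-les} P.~Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology \textbf{42} (2003), 1003--1063.

\bibitem{Se-tw} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. \textbf{1938}, Springer, 2008, 231--267.

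\bibitem{Se-q} P.~Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. \textbf{236} (2015), no.~1116.

\bibitem{Sm} S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84} (1962), 387--399.

\end{thebibliography}

\end{document}
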